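\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[all]{xy}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cO}{\mathcal O}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Hyponormal operators]{Relative extensions and hyponormal operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction.}

Let $H$ be a separable infinite dimensional Hilbert space, and let $q:\mathbb L(H)\to\mathcal Q=\mathbb L(H)/\mathbb K$ be the quotient map onto the Calkin algebra. Brown, Douglas and Fillmore proved in \cite{BDF1} that an operator $T$ is a compact perturbation of a normal operator exactly when $q(T)$ is normal and all the Fredholm indices of the operators $T-\lambda$ vanish. One can ask the same question when the equation $T^*T=TT^*$ is relaxed to the inequality $T^*T\geq TT^*$, which defines the \emph{hyponormal} operators. A compact perturbation of a hyponormal operator is \emph{essentially hyponormal}, meaning that the inequality holds in $\mathcal Q$, and none of its indices is positive. Is there any other obstruction?

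For essentially normal operators it follows from \cite{BDF1} that there is none, and for essential isometries this was shown in \cite{FSW}. Feldman, \cite{F}, studied the essentially subnormal and essentially hyponormal operators, and proved that the former have extensions which are normal modulo $\mathbb K$. To our knowledge the general question has remained open. Two things set it apart from the normal case. First, the $C^*$-algebra generated by $q(T)$ need not be nuclear, so there is no group of extensions in which to compute. Second, inequalities are usually lifted by exploiting some room in them, as in \cite{LS}, whereas a positive self-commutator is never invertible.

We show here that the index is the only obstruction. The approach is taken from the relative extension theory of Manuilov and Thomsen, \cite{MT}. They compare extensions of a $C^*$-algebra which agree on a given subalgebra, and find that for a semi-split ideal the difference is an extension of the quotient. We turn this into a method for lifting: we construct a lift which is correct only on a large ideal, and then measure the error in the quotient, which is abelian.

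Here is the plan in more detail. Let $t=q(T)$ be a hyponormal contraction, and let $\mathcal U$ be the universal $C^*$-algebra of a hyponormal contraction. The characters of $\mathcal U$ form the closed unit disc. Let $\mathcal I\subseteq\mathcal U$ consist of the elements which vanish at all characters $\lambda$, except perhaps those where $t-\lambda$ is left invertible but not invertible. The main task is to find a hyponormal operator $S$, with $\sigma(S)\subseteq\sigma(t)$, such that the diagram
\begin{equation}\label{intro}
\xymatrix{
\mathcal U \ar[rr]^-{a\mapsto a(t)} && \mathcal Q\\
\mathcal I \ar[u] \ar[rr]^-{a\mapsto a(S)} && \mathbb L(H)\ar[u]_-q }
\end{equation}
commutes. In Section \ref{rel} we show that $T$ and $S$ then differ by an essentially normal direct summand, whose indices can be computed. In Section \ref{disc} we lift $t$ when its spectrum is a disc. This case can always be reached by adding a normal summand, so what remains is to remove the extra spectrum again. Section \ref{hole} introduces a flow on hyponormal operators which opens a round hole of radius $r$ in the extra spectrum and leaves $t$ untouched. Infinitely many holes are needed, and the sum of their radii diverges. However, up to unitary equivalence the effect on $\mathcal I$ is only of order $r^2$, and the sum of the areas is finite. This gives convergence on $\mathcal I$, cf. Section \ref{limit}, and leads to the following result.

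\begin{thm}\label{introthm}
An operator $T\in\mathbb L(H)$ is the sum of a hyponormal operator and a compact operator if and only if
\begin{enumerate}
\item[i)] $q(T^*T-TT^*)\geq 0$, and
\item[ii)] $\ind(T-\lambda)\leq 0$ whenever $T-\lambda$ is Fredholm.
\end{enumerate}
In particular, the set of such sums is closed in norm.
\end{thm}

An example at the end shows that the norm of the compact operator is not controlled by the negative part of $T^*T-TT^*$.

\section{Extensions which agree on an ideal.}\label{rel}

We first fix the notation and list the results we use. Hilbert spaces are separable. The open disc with centre $c$ and radius $r$ is $D(c,r)$, and $\mathbb D$ is the closed unit disc. We write $T_1\simeq T_2$ when $T_1$ is unitarily equivalent to a compact perturbation of $T_2$. A \emph{polynomial} is a non-commutative polynomial in a variable and its adjoint.

Let $y$ be a hyponormal element of a unital $C^*$-algebra, i.e. $[y^*,y]\geq0$. Then $\|y\|$ is the spectral radius of $y$, and
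\begin{equation}\label{res}
\|(y-\lambda)^{-1}\|=\dist(\lambda,\sigma(y))^{-1},\qquad \lambda\notin\sigma(y),
\end{equation}
cf. \cite{MP}. Let $\sigma_l(y)$ be the left spectrum. A state which vanishes on $(y-\lambda)^*(y-\lambda)$ vanishes also on $(y-\lambda)(y-\lambda)^*$, and is therefore multiplicative on the unital $C^*$-algebra $C^*(y)$. Hence the quotient of $C^*(y)$ by the ideal generated by $[y^*,y]$ is $C(\sigma_l(y))$.

We need the following three theorems.
\begin{enumerate}
\item[(V)] Let $X\in\mathbb L(H)$, let $\pi$ be a unital representation of $C^*(q(X))$, and let $\epsilon>0$. There is a unitary $W$ such that $W(X\oplus\pi(q(X)))W^*-X$ is compact and of norm less than $\epsilon$, \cite{V}.
\item[(BDF)] Two essentially normal operators with the same essential spectrum and the same indices satisfy $T_1\simeq T_2$, \cite{BDF1}. When $Y$ is a contractible compact metric space, every unital injective $*$-homomorphism $C(Y)\to\mathcal Q$ lifts to a unital representation, \cite{BDF2}.
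\item[(K)] Let $B_1,B_2\subseteq\mathcal Q$ be separable $C^*$-subalgebras with $B_1B_2=0$, and let $E\subseteq\mathcal Q$ be a separable subspace with $[E,B_1]\subseteq B_1$. There is a positive contraction $e\in\mathcal Q$ which commutes with $E$ and satisfies $eB_1=0=(1-e)B_2$. This is Kasparov's technical theorem, cf. \cite{H}.
\end{enumerate}
A special case of (V) is that $T\simeq T\oplus N$ when $T$ is essentially hyponormal and $N$ is normal with spectrum in $\sigma_l(q(T))$.

The next lemma is our version of the identification in \cite{MT} of the relative extension group of an ideal. The two extensions are not assumed to be invertible.

\begin{lemma}\label{split}
Let $A$ be a separable unital $C^*$-algebra and $I$ an ideal with $A/I=C(\Gamma)$. Let $\tau_0,\tau_1:A\to\mathcal Q$ be unital $*$-homomorphisms which agree on $I$. After adding the same unital split extension of $A/I$ to $\tau_0$ and $\tau_1$, there is a projection $p\in\mathcal Q$ which commutes with both, such that $p\tau_0(I)=0$ and $(1-p)\tau_0=(1-p)\tau_1$.
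\begin{proof}
Apply (K) with $B_1=\tau_0(I)$, with $B_2$ generated by $(\tau_0-\tau_1)(A)$, and with $E=\tau_0(A)+\tau_1(A)$. The map $g\otimes a\mapsto g(e)\tau_0(a)$ on $C_0(0,1]\otimes A$ annihilates $C_0(0,1]\otimes I$. It therefore defines a unital $*$-homomorphism $\psi:C(Y)\to\mathcal Q$, where $Y$ is the cone over $\Gamma$.

Take a unital representation of $C([0,1]\times\Gamma)$ which is injective modulo $\mathbb K$. Add its restriction to $C(\Gamma)$ to $\tau_0$ and $\tau_1$, and add the image of the first coordinate to $e$. Then $\psi$ becomes injective, and it lifts by (BDF). Let $p$ be the image in $\mathcal Q$ of the spectral projection of $[\frac12,1]\times\Gamma$ for the lift. It commutes with the range of $\psi$.

Choose $g,h\in C[0,1]$ with $g(0)=h(1)=0$, $g=1$ on $[\frac12,1]$ and $h=1$ on $[0,\frac12]$. Then $p=pg(e)$, so that $\tau_0(a)p=\psi(g\otimes a)p=p\tau_0(a)$, and this is zero when $a\in I$. Furthermore $1-p=(1-p)h(e)$ annihilates $B_2$ from both sides. This gives the remaining assertions.
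\end{proof}
\end{lemma}

Let $\mathcal U$ be the universal unital $C^*$-algebra generated by a hyponormal contraction $x$. When $a\in\mathcal U$ and $y$ is a hyponormal contraction, $a(y)$ denotes the image of $a$ under $x\mapsto y$. Given a hyponormal contraction $t\in\mathcal Q$, set
$$
\Gamma=\sigma_l(t),\qquad \Omega=\sigma(t)\setminus\Gamma,\qquad F=\mathbb D\setminus\Omega,
$$
$$
\mathcal I=\{a\in\mathcal U:\ a(z)=0\ \ \forall z\in F\}.
$$
Note that $\Omega$ is open and that $\mathcal U/\mathcal I=C(F)$. For $\lambda\in\Omega$ choose $m>0$ such that $|t-\lambda|\geq m$ and $\dist(\lambda,F)\geq m$, and set
$$
b_\lambda=(x-\lambda)\max\{|x-\lambda|,m\}^{-1}\in\mathcal U .
$$
Then $b_\lambda$ is a contraction, $b_\lambda(t)$ is an isometry, and $b_\lambda(z)=(z-\lambda)/|z-\lambda|$ for $z\in F$. Thus $1-b_\lambda^*b_\lambda$ and $1-b_\lambda b_\lambda^*$ lie in $\mathcal I$. Suppose that $s\in\mathcal Q$ is a hyponormal contraction with $a(s)=a(t)$ for all $a\in\mathcal I$. Then $b_\lambda(s)$ is an isometry with the same range projection as $b_\lambda(t)$, and $b_\lambda(s)^*b_\lambda(t)$ is unitary.

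\begin{prop}\label{compare}
Let $t=q(T)$ be a hyponormal contraction. Let $S$ be a hyponormal operator with $\sigma(S)\subseteq\sigma(t)$ such that (\ref{intro}) commutes, and put $s=q(S)$. Then $T\simeq S\oplus M$, where $M$ is essentially normal with essential spectrum in $\Gamma$, and
$$
\ind(M-\lambda)=\begin{cases}\ind(T-\lambda),&\lambda\notin\sigma(t),\\ \ind\left(b_\lambda(s)^*b_\lambda(t)\right),&\lambda\in\Omega.\end{cases}
$$
\begin{proof}
Let $A=C^*(s\oplus t)$, and let $I$ be the image of $\mathcal I$ in $A$. Since $F\cap\sigma(t)=\Gamma$, we have $A/I=C(\Gamma)$. By Lemma \ref{split} there is a normal operator $N$ with spectrum in $\Gamma$ such that, modulo $\mathbb K$ and for one and the same decomposition of the Hilbert space,
$$
S\oplus N=T_0\oplus M_0,\qquad T\oplus N=T_0\oplus M_1 .
$$
Here $M_0$ and $M_1$ are essentially normal with essential spectrum in $\Gamma$. The transpose $M_0'$ of $M_0$ has the same essential spectrum as $M_0$ and the opposite indices. By (BDF) and (V),
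$$
T\simeq T\oplus N\oplus M_0\oplus M_0'\simeq S\oplus M,\qquad\text{where } M=N\oplus M_1\oplus M_0'.
$$
The first index formula holds because $S-\lambda$ is invertible. For $\lambda\in\Omega$ the decomposition shows that the index of $b_\lambda(s)^*b_\lambda(t)$ is $\ind(M_1-\lambda)-\ind(M_0-\lambda)=\ind(M-\lambda)$.
\end{proof}
\end{prop}

\section{When the spectrum is a disc.}\label{disc}

By a \emph{$\delta$-lift} of $t\in\mathcal Q$ we mean an operator $X$ with $q(X)=t$, $\|X\|\leq1+\delta$ and $[X^*,X]\geq-\delta$. The first lemma is a controlled form of a known way to lift homotopies approximately, cf. \cite{Sh} and \cite{CS}.

\begin{lemma}\label{path}
Let $S$ be a hyponormal contraction, and let $t_s$, $s\in[0,1]$, be a norm-continuous path of hyponormal contractions in $\mathcal Q$ with $t_0=q(S)$. For every $\delta>0$ there is a $\delta$-lift $X$ of $t_1$ such that $\|X-S\|\leq\delta+\sup_s\|t_s-t_0\|$.
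\begin{proof}
Let $T_0=S$, and let $T_j$ be a lift of $t_{j/n}$, $j=1,\dots,n$. Let $\theta_j$ be the piecewise linear function on $[0,1]$ with $\theta_j(1-i/n)=\delta_{ij}$. Take an approximate unit $\{u_m\}$ in $\mathbb K$ which is quasi-central for the $T_j$'s, \cite{A}, and set $X_m=\sum_j\theta_j(u_m)T_j$. Then $q(X_m)=t_1$.

In $\ell^\infty(\mathbb L(H))/c_0(\mathbb L(H))$, consider the unital $C^*$-algebra generated by $u=(u_m)$, the $T_j$'s and $\mathbb K$. The element $u$ is central and $(1-u)\mathbb K=0$. In an irreducible representation $u$ is therefore a scalar. If the scalar is $1$, then $(X_m)$ and $S$ have the same image. If not, the representation annihilates $\mathbb K$. The image of $S$ is then that of $t_0$, and the image of $(X_m)$ is that of a convex combination of two consecutive $t_{j/n}$'s. It follows that $X_m$ has the required properties when first $n$ and then $m$ is large enough.
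\end{proof}
\end{lemma}

To pass from approximate to exact inequalities we borrow positivity from an auxiliary operator. A \emph{sink at $\lambda$} is a hyponormal operator $\Sigma$, together with a unit vector $\eta$ and a number $\kappa>0$, such that
$$
\Sigma^*\eta=\overline\lambda\eta,\qquad [\Sigma^*,\Sigma]\geq2\kappa\,\eta\eta^* .
$$
Here $\eta\eta^*$ is the projection onto $\mathbb C\eta$. We call $D(\lambda,\sqrt\kappa)$ the disc of the sink.

Suppose we are given sinks $(\Sigma_j,\eta_j,\kappa_j)$ at $\lambda_j$, $j=1,\dots,n$, and polynomials $g,a_1,\dots,a_n$. For $\tau\geq0$ and an element $y$ of a unital $C^*$-algebra, put $y_\tau=y+\tau g(y)$ and
$$
\Delta_\tau(y)=[y_\tau^*,y_\tau]+\tau\sum_j\Big(|a_j(y)|^2-\kappa_j^{-1}(y_\tau-\lambda_j)|a_j(y)|^2(y_\tau-\lambda_j)^*\Big).
$$
For $X\in\mathbb L(H)$ define
$$
\widehat X_\tau=\begin{pmatrix}X_\tau&0\\ \Psi&\bigoplus_j1_H\otimes\Sigma_j\end{pmatrix},\qquad \Psi v=\left(\sqrt\tau\,a_j(X)v\otimes\eta_j\right)_{j=1}^n .
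$$
The upper left entry of $[\widehat X_\tau^*,\widehat X_\tau]$ is $[X_\tau^*,X_\tau]+\Psi^*\Psi$. The lower left entry has the components $\sqrt\tau\,a_j(X)(\lambda_j-X_\tau)^*\otimes\eta_j$. The lower right entry is $\bigoplus_j1\otimes[\Sigma_j^*,\Sigma_j]-\Psi\Psi^*$, which dominates $\bigoplus_j\kappa_j1\otimes\eta_j\eta_j^*$ when $\|\Psi\|^2\leq\min_j\kappa_j$. By completing the square we find that
\begin{equation}\label{schur}
[\widehat X_\tau^*,\widehat X_\tau]\geq\Delta_\tau(X)\oplus0
\end{equation}
for all small $\tau$, uniformly for $\|X\|\leq2$.

\begin{lemma}\label{descent}
Let $y$ be hyponormal, and assume that the discs of the sinks cover $\sigma_l(y)$. Then $g,a_1,\dots,a_n$ can be chosen such that $\Delta_\tau(y)$ is positive and invertible for all small $\tau>0$.
\begin{proof}
By approximating a partition of unity, choose the $a_j$'s such that
$$
h=\sum_j\Big(|a_j(y)|^2-\kappa_j^{-1}(y-\lambda_j)|a_j(y)|^2(y-\lambda_j)^*\Big)
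$$
is strictly positive at every character of $C^*(y)$. Let $\mathcal S$ be the compact convex set of states on $C^*(y)$ which vanish on $[y^*,y]$. For $b\in C^*(y)$ set $db=[y^*,b]+[b^*,y]$.

We claim that $h+db$ is strictly positive on $\mathcal S$ for some $b$. If not, the Hahn--Banach theorem gives a state $\omega\in\mathcal S$ such that $\omega(h)\leq0$ and $\omega(db)=0$ for all $b$. Using both $b$ and $ib$ we see that $\omega([y^*,b])=0$ for all $b$, so $\omega$ is a trace. It vanishes on the positive element $[y^*,y]$, and hence on the ideal which this element generates. Thus $\omega$ is an average of characters, and $\omega(h)>0$. This contradiction proves the claim.

We may take $b=g(y)$ for a polynomial $g$. By compactness of the state space there are $L,\beta>0$ such that $L[y^*,y]+h+db\geq\beta$. For $\tau\leq1/L$ we obtain
$$
\Delta_\tau(y)=[y^*,y]+\tau(h+db)+O(\tau^2)\geq\tau\beta-O(\tau^2). \qedhere
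$$
\end{proof}
\end{lemma}

Fix a hyponormal contraction $t\in\mathcal Q$. We call an operator \emph{standard} when it equals $\pi(t)$ for a unital representation $\pi$ of $C^*(t)$. We call it \emph{$\epsilon$-standard} when it is joined to a standard operator $\Pi$ by a norm-continuous path of hyponormal operators which stays within $\epsilon$ of $\Pi$.

\begin{lemma}\label{sinks}
For every $\lambda\in\sigma(t)$ and $\epsilon>0$ there is an $\epsilon$-standard sink at $\lambda$.
\begin{proof}
When $\lambda\in\sigma_l(t)$ the scalar $\lambda$ is standard, and we use $\lambda$ plus $\epsilon$ times the unilateral shift.

Otherwise, cover $\sigma_l(t)$ by the discs of finitely many $\frac\epsilon2$-standard sinks of this kind, and apply Lemma \ref{descent} to $t$. Let $X=\pi(t)$ with $\pi$ faithful. For small $\tau>0$ it follows from (\ref{schur}) that $\widehat X_\tau$ is $\epsilon$-standard, and that its self-commutator dominates a positive multiple of $1\oplus0$. The operator $X-\lambda$ is bounded below but not surjective, and so the same is true of $X_\tau-\lambda$. Take a unit vector $v$ with $X_\tau^*v=\overline\lambda v$. Then $\widehat X_\tau$ is a sink at $\lambda$ with $\eta=v\oplus0$.
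\end{proof}
\end{lemma}

\begin{prop}\label{disclift}
A hyponormal element $t\in\mathcal Q$ with $\sigma(t)=\mathbb D$ lifts to a hyponormal contraction.
\begin{proof}
Lemma \ref{path}, applied to $S=0$ and the path $st$, shows that $t$ has $\delta$-lifts for all $\delta>0$. We prove that for every $\epsilon\in(0,1)$ there is a $\delta\in(0,\epsilon)$ with the following property: every $\delta$-lift of $t$ lies within $20\epsilon$ of a $\delta'$-lift, for each $\delta'>0$. Using this with $\epsilon=2^{-n}$ we then get a Cauchy sequence whose limit is the desired lift.

Cover $\mathbb D$ by the discs of finitely many $\epsilon$-standard sinks, and apply Lemma \ref{descent} to $x\in\mathcal U$. Fix $\tau_0>0$ such that for $0<\tau\leq\tau_0$ and $\|X\|\leq2$, the element $\Delta_\tau(x)$ is positive and invertible, (\ref{schur}) holds, and $\|\widehat X_\tau-\widehat X_0\|\leq\epsilon$. A sequence of $\frac1m$-lifts defines a hyponormal contraction in $\ell^\infty(\mathbb L(H))/c_0(\mathbb L(H))$. Hence there is a $\delta\in(0,\epsilon)$ such that $\Delta_{\tau_0}(X)\geq0$ for all $\delta$-lifts $X$.

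Let $X$ be a $\delta$-lift. By (\ref{schur}), $\widehat X_{\tau_0}$ is hyponormal, and $q(\widehat X_\tau)$ is hyponormal for all $\tau\in[0,\tau_0]$. Let $\tau$ decrease to $0$, and then deform the sinks to standard operators. This joins $\widehat X_{\tau_0}$ to $X\oplus\Pi$, with $\Pi$ standard, through essentially hyponormal operators within $2\epsilon$ of $X\oplus\Pi$. By (V) we obtain a hyponormal operator $S$ with $\|S-X\|\leq3\epsilon$, and a path of hyponormal elements from $q(S)$ to $t$ which stays within $2\epsilon$ of $t$.

Divide $S$ and the path by $1+4\epsilon$, and continue the path along the segment from $t/(1+4\epsilon)$ to $t$. This moves $S$ by at most $4\epsilon$. The new path consists of hyponormal contractions within $6\epsilon$ of $t$. Lemma \ref{path} now gives the required $\delta'$-lift.
\end{proof}
\end{prop}

\section{Opening a hole in the spectrum.}\label{hole}

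Write $R=VP^{1/2}$ with $V$ unitary. Then $R$ is hyponormal when $P\geq VPV^*$. We want to push the spectrum of $P$ away from $0$ by a function which is the identity on $[4r^2,\infty)$. Such a function is not operator monotone, and we compensate for this by moving $V$.

Fix a smooth compactly supported function $\varphi_0:(-\infty,4)\to[0,1]$ which is $1$ on $[0,1]$, and extend it by zero. By the Helffer--Sj\"ostrand formula, cf. \cite{D},
$$
\varphi_0(y)=\int(y-\zeta)^{-1}\,d\nu(\zeta),\qquad y\in\mathbb R .
$$
Here $\nu$ is a complex measure whose density is the $\overline\partial$-derivative of a smooth function with compact support in $\{\re\zeta<4\}$, and $\int|\im\zeta|^{-n}d|\nu|<\infty$ for all $n$. In particular, $\nu$ annihilates the functions which are holomorphic in that half-plane.

Let $r>0$ and $\varphi(y)=r^2\varphi_0(y/r^2)$. For self-adjoint elements $P,Q$ of a unital $C^*$-algebra, put
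$$
D=P-Q,\qquad G=G(s,\zeta)=(Q+sD-r^2\zeta)^{-1},
$$
$$
\Lambda=r^4\int\!\!\int_0^1G^2DG\ ds\,d\nu(\zeta),\qquad k(P,Q)=\tfrac12(\Lambda-\Lambda^*).
$$

\begin{lemma}\label{key}
Let $k=k(P,Q)$.
\begin{enumerate}
\item[i)] $\varphi(P)-\varphi(Q)=[k,Q]+LD+DL^*$, where $L$ depends continuously on $(P,Q)$.
\item[ii)] If $0\leq Q\leq P$ and $\|D\|\leq1$, then $\|P^{1/2}kQ\|\leq Cr^2$ for an absolute constant $C$.
\end{enumerate}
\begin{proof}
i) We have
$$
\frac{dG}{ds}=-GDG=[G^2DG,Q+sD]-G^2D .
$$
Integration gives $\varphi(P)-\varphi(Q)=[\Lambda,Q]+L_1D+DL_2$, with $L_1,L_2$ continuous in $(P,Q)$. Take self-adjoint parts.

ii) Put $\xi=D^{1/2}$ and $z=r^2\zeta$. We write $\cO$ for any operator whose norm is bounded by a constant times a power of $|\im\zeta|^{-1}$, uniformly in $s,r,P$ and $Q$, for $\zeta$ in a bounded set. Since $P=Q+\xi^2$, it suffices to show that
\begin{equation}\label{four}
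r^2\int_0^1E\,G^2DG\,Q\,ds=\cO,\qquad r^2\int_0^1E\,GDG^2\,Q\,ds=\cO
\end{equation}
for $E=Q^{1/2}$ and for $E=\xi$.

Let $G_s=(Q+sD+r^2)^{-1}$ and $X=\xi G_0\xi$, so that $0\leq X\leq r^{-2}$. The commuting operators
$$
Y=X(1+sX)^{-1},\qquad Z=X^{1/2}(1+sX)^{-1}
$$
satisfy
\begin{equation}\label{YZ}
0\leq Z^2\leq Y\leq(s+r^2)^{-1},\qquad \int_0^1Z^2\,ds\leq1 .
\end{equation}
The resolvent identity gives $G_s\xi=G_0\xi(1+sX)^{-1}$. Hence $\xi G_s\xi=Y$ and $r^2\xi G_s^2\xi\leq Z^2$. The latter means that $rG_s\xi$ is a contraction times $Z$. Now $G=BG_s$, where $B=\cO$ commutes with $G_s$, and $G=G_s+(z+r^2)G_sBG_s$. Therefore
\begin{equation}\label{fact}
r\xi G=Z\cO,\qquad r^2\xi G^2\xi=Z\cO Z,\qquad \xi G\xi=Y+Z\cO Z .
\end{equation}
Combining this with $GQ=1+zG-sG\xi^2$ we get
\begin{equation}\label{right}
\begin{split}
\xi GQ&=(1-sY)\xi+sZ\cO Z\xi+rZ\cO,\\
r^2\xi G^2Q&=sZ\cO Z\xi+rZ\cO .
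\end{split}
\end{equation}
By (\ref{YZ}), both of these operators are $\cO$.

Let $E=Q^{1/2}$. Since $\|Q^{1/2}G_s^{1/2}\|\leq1$ and $\|G_s^{1/2}\xi\|\leq s^{-1/2}$, both $EG\xi$ and $r^2EG^2\xi$ are of the form $s^{-1/2}\cO$. This proves (\ref{four}) in this case.

Let $E=\xi$. The two integrands are $(r^2\xi G^2\xi)(\xi GQ)$ and $(\xi G\xi)(r^2\xi G^2Q)$. Insert (\ref{fact}) and (\ref{right}), and use that $sY$ and $sZ^2$ are contractions which commute with $Z$. It follows that both integrands have the form
$$
Z\cO Z\xi+r(s+r^2)^{-3/2}\cO .
$$
The integral of the first term is $\cO$ by (\ref{YZ}) and the Cauchy--Schwarz inequality. So is that of the second, because $\int_0^1r(s+r^2)^{-3/2}ds\leq2$.
\end{proof}
\end{lemma}

The last inequality in (\ref{YZ}) is an elementary instance of spectral averaging, cf. \cite{BS}. The pointwise bound alone would lose a factor $\log\frac1r$, which would be too much in Section \ref{limit}.

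\begin{prop}\label{flow}
Let $R$ be a hyponormal contraction in a unital $C^*$-algebra $A$. Let $\overline{D(c,2r)}\subseteq\mathbb D$, and assume that $R-c=V|R-c|$ for a unitary $V\in A$. There is a norm-continuous path $R_\tau$, $\tau\in[0,1]$, of hyponormal contractions in $A$, which starts at $R$, is $C^1$ on $(0,1]$, and has the following properties. Here $\pi$ is any unital $*$-homomorphism on $A$.
\begin{enumerate}
\item[i)] $\sigma(R_1)\cap D(c,r)=\emptyset$.
\item[ii)] $\sigma(\pi(R_\tau))\subseteq\sigma(\pi(R))\cup\overline{D(c,2r)}$.
\item[iii)] If $\pi(R)$ is normal, then so is $\pi(R_\tau)$. If $\sigma(\pi(R))$ is disjoint from $\overline{D(c,2r)}$, then $\pi(R_\tau)=\pi(R)$.
\item[iv)] $\big\||R_\tau-c|\,\dot R_\tau\,|R_\tau-c|\big\|\leq Cr^2$, for an absolute constant $C$.
\end{enumerate}
\begin{proof}
Solve the equations
\begin{equation}\label{ode}
\dot P=\varphi(P),\qquad \dot V=k(P,VPV^*)V,
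\end{equation}
with initial values $|R-c|^2$ and $V$. On bounded sets the right hand sides are bounded and Lipschitz, and $k$ is skew-adjoint. Hence there is a unique solution, it exists for all times, and $V_\tau$ is unitary. By uniqueness, $*$-homomorphisms take solutions to solutions. Set
$$
R_\tau=c+V_\tau P_\tau^{1/2},\qquad Q_\tau=V_\tau P_\tau V_\tau^* .
$$
Then $\dot Q=\varphi(Q)+[k,Q]$. By Lemma \ref{key} i), the self-commutator $D=P-Q$ of $R_\tau$ satisfies $\dot D=LD+DL^*$. Thus $D_\tau=B_\tau D_0B_\tau^*\geq0$, where $\dot B=LB$ and $B_0=1$.

The operator $P_\tau$ is obtained by applying the flow of the scalar equation $\dot y=\varphi(y)$ to $P_0$. Hence $P_\tau\geq\tau r^2$. This gives i) and the differentiability.

For ii) we may suppose that $\pi$ is the identity. Let $|\lambda-c|>2r$, and assume that $\lambda\in\sigma_l(R_\tau)$. A state which vanishes on $|R_\tau-\lambda|^2$ is multiplicative on $C^*(P_\tau,V_\tau)$, because its GNS vector is an eigenvector for $P_\tau$ and $V_\tau$. Solving (\ref{ode}) backwards we see that this algebra contains $P_0$ and $V_0$. The values of the character form a scalar solution of (\ref{ode}) with $P>4r^2$, and such a solution is constant. So $\lambda\in\sigma(R)$. Consequently, when $\lambda\notin\sigma(R)\cup\overline{D(c,2r)}$, the path $R_\tau-\lambda$ consists of left invertible elements. It starts at an invertible element and therefore consists of invertible elements. This proves ii), and it follows that $\|R_\tau\|\leq1$.

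The first part of iii) follows from $D_\tau=B_\tau D_0B_\tau^*$. In the second part, (\ref{res}) shows that $\pi(P_0)\geq\pi(Q_0)\geq d^2$ for some $d>2r$. Then $\pi(G)$ is holomorphic in $\{\re\zeta<4\}$. Hence $\pi$ annihilates both right hand sides of (\ref{ode}) at time $0$, and the image of the solution is constant.

Finally,
$$
P^{1/2}\dot RP^{1/2}=P^{1/2}kQV+\tfrac12P^{1/2}V\varphi(P),
$$
so iv) follows from Lemma \ref{key} ii).
\end{proof}
\end{prop}

\section{Convergence on the ideal.}\label{limit}

Let $t=q(T)$ be a hyponormal contraction, and let $\Gamma,\Omega,F$ and $\mathcal I$ be as in Section \ref{rel}. The next lemma converts Proposition \ref{flow} iv) into a norm estimate. The unitary in it is a variant of Kato's adiabatic transport, \cite{K}.

\begin{lemma}\label{align}
Let $\mathcal F\subseteq\mathcal I$ be finite and $\epsilon>0$. There are elements $f_a\in\mathcal I$ with $\|f_a-a\|\leq\epsilon$, $a\in\mathcal F$, and a constant $C'$ with the following property. Let $R_\tau$ be a path of operators as in Proposition \ref{flow}, with $c\in F$, such that $a(R_\tau)-a(R_0)\in\mathbb K$ for all $a\in\mathcal I$ and all $\tau$. Then there is a unitary $W\in1+\mathbb K$ such that
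$$
\|W^*f_a(R_1)W-f_a(R_0)\|\leq C'r^2,\qquad a\in\mathcal F .
$$
\begin{proof}
Take real functions $\chi,\chi_1\in C_c^\infty(\frac14,\infty)$ with $0\leq\chi\leq\chi(1)=1$ and $\chi_1\chi=\chi$. Let $h$ be a self-adjoint polynomial in $x$ which is very close to an element far out in an approximate unit of $\mathcal I$. Let $w_a$ be a polynomial close to $a$. Then $|h(z)|<\frac14$ on $F$, so the elements
$$
e=\chi_1(h),\qquad f_a=\chi(h)w_a\chi(h)
$$
lie in $\mathcal I$, and we can arrange that $\|f_a-a\|\leq\epsilon$. Note that $ef_a=f_ae=f_a$.

We now evaluate everything at $R_\tau$, $\tau>0$, and put $\rho=|R_\tau-c|$. In this proof, \emph{bounded} means bounded by a constant which is independent of the path and of $c,r,\tau$. By hyponormality, both $R_\tau-c$ and $(R_\tau-c)^*$ are $\rho$ times a contraction. Every polynomial $w$ therefore satisfies
\begin{equation}\label{rho}
w(R_\tau)=w(c)+\rho B
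\end{equation}
with $B$ bounded. By functional calculus, (\ref{rho}) also holds for $\chi(h)$ and $\chi_1(h)$. It holds for $\exp(iyh)$, $y\in\mathbb R$, with $\|B\|=O(|y|)$.

It follows from (\ref{rho}) that $w(R_\tau)\rho$ is $\rho$ times a bounded operator, and that $e$ is $\rho$ times a bounded operator. By the Leibniz rule and Proposition \ref{flow} iv) we get $\|\rho\dot w\rho\|=O(r^2)$ for every polynomial $w$. The formula
$$
\frac d{d\tau}\exp(iyh)=i\int_0^y\exp(iy'h)\,\dot h\,\exp(i(y-y')h)\,dy'
$$
gives the same estimate for $\exp(iyh)$, with an extra factor $(1+|y|)^3$. Fourier inversion then gives it for $\chi(h)$ and $\chi_1(h)$. With $f=f_a$ we conclude that
\begin{equation}\label{corner}
\|e\dot ee\|+\|e\dot fe\|=O(r^2).
\end{equation}

Put $K=\dot ee-e\dot e$. This is a compact skew-adjoint operator which is continuous in $\tau\in(0,1]$. By differentiating $f=efe$ we find that $\dot f=\dot ef+f\dot e+e\dot fe$, and hence
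$$
\dot f-[K,f]=e\dot fe+(e\dot ee)f+f(e\dot ee).
$$
This is $O(r^2)$ by (\ref{corner}). Choose $\tau_0>0$ such that $\|f_a(R_{\tau_0})-f_a(R_0)\|\leq r^2$ for $a\in\mathcal F$, and solve $\dot W=KW$ with $W_{\tau_0}=1$. The derivative of $W^*fW$ is $W^*(\dot f-[K,f])W$, so $W_1$ has the stated property.
\end{proof}
\end{lemma}

We shall also use a theorem of Putnam, \cite{P}, cf. \cite{MP}: if a hyponormal operator has no normal direct summand, then every open set which meets its spectrum meets it in a set of positive area.

\begin{prop}\label{ideal}
After replacing $T$ by $T\oplus\gamma1$, where $\gamma\in\Gamma$, there is a hyponormal operator $S$ such that $\sigma(S)\subseteq\sigma(t)$, the diagram (\ref{intro}) commutes, and $b_\lambda(q(S))^*b_\lambda(t)$ has index zero for all $\lambda\in\Omega$.
\begin{proof}
\emph{The holes.} Let $O=D(0,1)\setminus\sigma(t)$. Choose discs $D(c_j,r_j)$, $j=1,2,\dots$, whose union has full measure in $O$, such that
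$$
\overline{D(c_j,2r_j)}\subseteq O\setminus\bigcup_{i<j}\overline{D(c_i,r_i)} .
$$
This can be done in rounds. In each round we take finitely many disjoint closed discs which fill half of the area of the remaining open set, and remove the concentric discs of half the radius. The discs $D(c_j,r_j)$ are disjoint, so $\sum_jr_j^2\leq1$. (If $O$ is empty, Proposition \ref{disclift} gives $S$ directly.)

Let $N$ be a normal operator whose spectrum and essential spectrum are $F$. By Proposition \ref{disclift} there is a hyponormal contraction $R^{(0)}$ which lifts $t\oplus q(N)$. We construct hyponormal contractions $R^{(j)}$ such that
\begin{enumerate}
\item[a)] $q(R^{(j)})=t\oplus n_j$, where $n_j$ is normal, $\sigma(n_j)\subseteq F$, and $\ind(n_j-\lambda)=0$ for $\lambda\in\Omega$;
\item[b)] $\sigma(R^{(j)})\cap D(c_i,r_i)=\emptyset$ for $i\leq j$.
\end{enumerate}
Given $R^{(j-1)}$, put $R=R^{(j-1)}\oplus c_j1_{H_j}$, where $H_j$ is a new copy of $H$. The kernel and the cokernel of $R-c_j$ are both infinite dimensional. Hence $R-c_j=V|R-c_j|$ for a unitary $V$. Apply Proposition \ref{flow} in $C^*(R,V)$, with $c=c_j$ and $r=r_j$, and let $R^{(j)}=R_1$. Then b) follows from i) and ii).

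Since $t-c_j$ is invertible, the unitary $q(V)$ commutes with the projection onto the summand of $t$. We can therefore apply ii) and iii) to each of the two summands. This shows that $q(R_\tau)$ is the direct sum of $t$ and a continuous path of normal elements with spectrum in $F$. Thus a) holds, and the path satisfies the assumptions of Lemma \ref{align}.

From now on we let $R^{(j)}$ act as the scalar $\gamma$ on $\bigoplus_{i>j}H_i$, so that all the operators act on the same space. This affects neither a) nor b), and it extends $a(R^{(j)})$ by zero when $a\in\mathcal I$. We replace $T$ by the operator $T\oplus\gamma1$ on that space. Then $a(q(R^{(j)}))=a(t)$ for $a\in\mathcal I$, and it follows from a) that
\begin{equation}\label{indj}
\ind\left(b_\lambda(q(R^{(j)}))^*b_\lambda(t)\right)=0,\qquad\lambda\in\Omega .
\end{equation}

\emph{The limit.} Let $a_1,a_2,\dots$ be dense in $\mathcal I$. Let $C_n'$ be the constant from Lemma \ref{align} for $\{a_1,\dots,a_n\}$ and $\epsilon=2^{-n}$. Choose $j_1<j_2<\cdots$ such that $C_n'\sum_{j>j_n}r_j^2\leq2^{-n}$. Apply the lemma to each of the steps between $j_n$ and $j_{n+1}$, with the same elements $f_a$. This gives a unitary $W_n\in1+\mathbb K$ such that
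$$
\left\|W_n^*a_i(R^{(j_{n+1})})W_n-a_i(R^{(j_n)})\right\|\leq3\cdot2^{-n},\qquad i\leq n .
$$
Let $U_n=W_{n-1}\cdots W_1$ and $S_n=U_n^*R^{(j_n)}U_n$. Then $\pi(a)=\lim_na(S_n)$ exists in norm for all $a\in\mathcal I$, and $\pi$ is a representation of $\mathcal I$ with $q(\pi(a))=a(t)$.

The non-degenerate part of $\pi$ extends to a representation of $\mathcal U$. Let $S'$ be the image of $x$, and let $S=S'\oplus\gamma1$, where the second summand acts on the null space of $\pi$. Then $S$ is hyponormal and $a(S)=\pi(a)$ for $a\in\mathcal I$. In other words, (\ref{intro}) commutes.

\emph{The spectrum.} Let $d\in\mathcal U$ be the negative part of $(x-c_i)(x-c_i)^*-r_i^2$. By b) and (\ref{res}), $d(S_n)=0$ for large $n$. Hence $\pi(d\mathcal I)=0$, and $d(S')=0$. Since $S'$ is hyponormal, it follows that $\sigma(S')\cap D(c_i,r_i)=\emptyset$. Thus $\sigma(S')\setminus\sigma(t)$ has area zero.

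Write $S'$ as the direct sum of a normal operator and an operator without normal summands. By Putnam's theorem the spectrum of the latter lies in $\sigma(t)$. On the normal summand $\mathcal I$ acts non-degenerately, and by functions which vanish on $F$. Its spectrum therefore lies in $\overline\Omega$. Thus $\sigma(S)\subseteq\sigma(t)$.

\emph{The index.} Let $\lambda\in\Omega$, and let $v$ be the column with entries $b_\lambda$ and $(1-b_\lambda^*b_\lambda)^{1/2}$. Then $v^*v=1$ and $vv^*-\diag(1,0)\in M_2(\mathcal I)$. So the range projections of the isometries $v(S_n)$ converge in norm to that of $v(S)$, and $v(S)^*v(S_n)$ is invertible for large $n$. Its image in $\mathcal Q$ is $b_\lambda(q(S))^*b_\lambda(q(S_n))$, which therefore has index zero. The three isometries $b_\lambda(q(S))$, $b_\lambda(q(S_n))$ and $b_\lambda(t)$ have the same range projection, and $q(S_n)=q(R^{(j_n)})$. The conclusion now follows by multiplying with the unitary in (\ref{indj}).
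\end{proof}
\end{prop}

\section{Hyponormal operators.}

By combining Proposition \ref{ideal} with Proposition \ref{compare} we obtain a structure theorem in which no index condition is assumed.

\begin{thm}\label{structure}
Let $T$ be essentially hyponormal, and put $t=q(T)$. Then $T\simeq S\oplus M$, where $S$ is hyponormal with $\sigma(S)\subseteq\sigma(t)$, and $M$ is essentially normal with essential spectrum in $\sigma_l(t)$. Furthermore, $\ind(M-\lambda)=\ind(T-\lambda)$ for $\lambda\notin\sigma(t)$, and $\ind(M-\lambda)=0$ for $\lambda\in\sigma(t)\setminus\sigma_l(t)$.
\begin{proof}
We may assume that $\|t\|\leq1$. By (V) we have $T\simeq T\oplus\gamma1$ for $\gamma\in\sigma_l(t)$, so the two propositions apply.
\end{proof}
\end{thm}

It remains to deduce Theorem \ref{introthm}.

\begin{proof}
Both conditions are insensitive to compact perturbations, and $\ker(S-\lambda)\subseteq\ker(S-\lambda)^*$ when $S$ is hyponormal. So they are necessary. They define a closed set because the set of Fredholm operators of a given index is open.

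Assume that i) and ii) hold. Put $\Gamma=\sigma_l(q(T))$, and write $T\simeq S\oplus M$ as in Theorem \ref{structure}. Let $O_1,O_2,\dots$ be the bounded components of $\mathbb C\setminus\Gamma$. The index of $M-\lambda$ on $O_j$ is a number $-m_j\leq0$. Let $B_j$ be multiplication by $z$ on the Bergman space of $O_j$. It is subnormal and essentially normal, its spectrum is $\overline{O_j}$, and $B_j-\lambda$ is Fredholm of index $-1$ for $\lambda\in O_j$, cf. \cite{ACM}.

We have $[B_j^*,B_j]=H_j^*H_j$, where $H_j$ is the Hankel operator with symbol $\overline z$. On $O_j$ this symbol differs from
$$
\frac1\pi\int_{O_j}\frac{dA(w)}{z-w}
$$
by a bounded holomorphic function, and the displayed function is bounded by $2(\area(O_j)/\pi)^{1/2}$. Hence $\|[B_j^*,B_j]\|\leq4\area(O_j)/\pi$, and these numbers are summable.

Let $B$ be the direct sum, over all $j$, of $m_j$ copies of $B_j$. By what we have just seen, $B$ is hyponormal and essentially normal. When $\lambda\notin\Gamma\cup O_j$ we have $\|(B_j-\lambda)^{-1}\|\leq\dist(\lambda,\Gamma)^{-1}$. So $B$ has essential spectrum in $\Gamma$, and it has the same indices as $M$ outside $\Gamma$. Let $N$ be a normal operator whose spectrum and essential spectrum are $\Gamma$. By (V) and (BDF),
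$$
T\simeq T\oplus N\simeq S\oplus M\oplus N\simeq S\oplus B\oplus N,
$$
and the last operator is hyponormal.
\end{proof}

\begin{remark}
The operator $B$ is subnormal, but our construction of $S$ gives only hyponormality. We do not settle the corresponding question for the essentially subnormal operators of \cite{F}.
\end{remark}

Finally, we show that the compact operator in Theorem \ref{introthm} may have to be large, even when $T$ is almost hyponormal in norm. Let $e_1,e_2,\dots$ be an orthonormal basis of $H$, and fix $n$. Put $Te_j=(1-\frac{j-1}n)^{1/2}e_{j+1}$ for $j\leq n$, and $Te_j=0$ for $j>n$. Then $T$ is a contraction with $[T^*,T]\geq-\frac1n$. If $K$ is compact and $T+K$ is hyponormal, then $T+K$ is normal by Putnam's theorem, so that $\|(T+K)e_1\|=\|(T+K)^*e_1\|$. Since $\|Te_1\|=1$ and $T^*e_1=0$, this forces $\|K\|\geq\frac12$.

\end{document}
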